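\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\dv}{\partial}
\newcommand{\Dp}{\mathcal D^{+}}
\newcommand{\Dm}{\mathcal D^{-}}
\newcommand{\BB}{\mathcal S}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\Ball}{\mathbb B}
\newcommand{\ri}{\,\lrcorner\,}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{\sffamily Sharp Solvability and Sharp H\"older Regularity\\ for the Dirac--Beltrami Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
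\maketitle

\begin{abstract}
Duse showed that the $W^{1,2}$ Dirichlet problem for $\Div A\nabla u=0$, with $A$ measurable and normal, is equivalent to a half-Dirichlet problem for the Dirac--Beltrami equation $\Dm F=\MM\Dp F$, where $\|\MM\|\le M<1$. We prove this equivalence, unique solvability and the Neumann series representation in $W^{1,p}$ for all $1+M<p<1+1/M$. This range is optimal. Normality is not needed, systems are allowed, and the domain is any bounded $C^2$-domain. The main step is that the tangential Beurling--Ahlfors transform of every convex domain in $\R^n$ has $L^p$-norm exactly $p^*-1$. We also determine the optimal H\"older exponent for Dirac--Beltrami systems in each dimension, and with it the exact value of $M$ at which continuity is lost. In odd dimensions this exponent is strictly larger than the one given by optimal higher integrability.
\end{abstract}

\tableofcontents

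\section{\sffamily Introduction}

\subsection{\sffamily Introduction}

Our purpose is to find the exact limits of the first order approach to the Dirichlet problem
\begin{align}\label{eq:Dir}
\left\{\begin{array}{ll}
\Div A(x)\nabla u(x)=\Div G(x), & x\in\Om,\\
u(x)=\phi(x), & x\in\dv\Om,
\end{array}\right.
\end{align}
when $A$ is only bounded, measurable and uniformly elliptic.

Suppose for the moment that $G=0$. The field $E=\nabla u$ is curl free, the field $B=A\nabla u$ is divergence free, and
\[
E-B=\MM(E+B),\qquad \MM=(I-A)(I+A)^{-1}.
\]
In the plane this is a Beltrami equation for $u+iv$, where $v$ is the stream function. If $\|\MM\|\le M<1$, its $L^p$-theory is governed by the \emph{critical interval}
\[
I_M=\Big(1+M,\,1+\frac1M\Big)=\{p: M(p^*-1)<1\},\qquad p^*=\max\Big\{p,\frac p{p-1}\Big\},
\]
and its solutions are H\"older continuous with the optimal exponent $(1-M)/(1+M)$; see \cite{As,AIS,AIM}.

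In \cite{Du}, building on \cite{IS}, Duse replaced the stream function in $\R^n$ by a bivector field $v$ with $\delta v=B$ and $dv=0$. Then $F=u+v$ solves the Dirac--Beltrami equation $\Dm F=\MM\Dp F$, where $\mathcal D^\pm=d\pm\delta$. His theory of the boundary value problem is set in $L^2$, and for general solutions he obtains the H\"older exponent $1/2$ when $n$ is odd and $M$ is small. We extend the boundary value theory to the whole critical interval, and we compute the H\"older exponent.

\subsection{\sffamily Main Results}

Throughout, $n\ge2$, $N\ge1$ and $\Lambda=\Lambda\R^n\otimes\R^N$. The setting of \cite{Du} is $N=1$; for $N>1$, \eqref{eq:Dir} is a system. The subscript $T$ refers to the tangential trace, and $\HH_T$ is the finite dimensional space of harmonic fields whose tangential trace vanishes. Precise definitions are in Section~\ref{sec:not}.

\begin{Thm}\label{thm:main}
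Let $\Om\subset\R^n$ be a bounded $C^2$-domain. Let $A\in L^\infty(\Om,\LL(\Lambda^1))$ satisfy $\langle A(x)\xi,\xi\rangle\ge\lambda|\xi|^2$ for some $\lambda>0$. Let $\MM=(I-A)(I+A)^{-1}$, extended by zero to the other degrees, and let $M=\|\MM\|_\infty$. Then $M<1$, and the following hold for all $p\in I_M$, $\phi\in W^{1-1/p,p}(\dv\Om,\R^N)$ and $G\in L^p(\Om,\Lambda^1)$.
\begin{itemize}
\item[(i)] Problem \eqref{eq:Dir} has exactly one weak solution $u\in W^{1,p}(\Om,\R^N)$.
\item[(ii)] There are unique $v\in W^{1,p}_T(\Om,\Lambda^2)$ with $v\perp\HH_T$, and $\omega\in\HH^1_T$, such that
\begin{align}\label{eq:gauge}
\delta v+\omega=A\nabla u-G,\qquad dv=0.
\end{align}
If $\dv\Om$ is connected, then $\omega=0$. The field $F=u+v$ solves
\begin{align}\label{eq:DB}
\left\{\begin{array}{ll}
\Dm F-\omega=\MM(\Dp F+\omega)+(I+\MM)G & \text{in }\Om,\\
F_T=\phi & \text{on }\dv\Om,
\end{array}\right.
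\end{align}
and $\|F\|_{W^{1,p}}+\|\omega\|_p\le C(\|\phi\|_{W^{1-1/p,p}}+\|G\|_p)$ with $C=C(\Om,N,M,p)$.
\item[(iii)] Conversely, if $F\in W^{1,p}(\Om,\Lambda)$ and $\omega\in\HH_T$ solve \eqref{eq:DB}, then $u=\langle F\rangle_0$ solves \eqref{eq:Dir}.
\end{itemize}
The interval is optimal: for every such $\Om$ and every $0<M<1$ there is a symmetric $A$ for which {\rm(i)} fails at each $p\in(1,\infty)\setminus I_M$.
\end{Thm}

\begin{rem}
Theorem 1.1 of \cite{Du} is the case where $p=2$, $N=1$, $G=0$, $A$ is normal and $\Om$ is diffeomorphic to a ball. There $\MM$ is extended to trivectors by its exterior extension; either choice forces $dv=0$. The correction $\omega$ appears in the treatment of finitely connected domains in \cite{Du}. Simple connectivity alone does not remove it: in the shell $1<|x|<2$ of $\R^3$, the function $u=1/|x|$ has $\nabla u\in\HH_T^1$.
\end{rem}

Theorem \ref{thm:main} will be deduced from a result on the fully nonlinear equation. Let $P_T$ be the orthogonal projection of $L^2(\Om,\Lambda)$ onto the closure of $dC_0^\infty(\Om,\Lambda)$. The \emph{tangential Beurling--Ahlfors transform} is
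\[
\BB_T=2P_T-I.
\]
It exchanges $\Dp F$ and $\Dm F$ when $F_T=0$, which is how it is defined in \cite{Du}. For $\Om=\R^n$ it is the operator $\BB$ of \cite{DS,IM}. The tangential Cauchy transform $\mathcal C_T$ and the harmonic projection $\Pi$ are defined in Lemma \ref{lem:HodgeLp}.

\begin{Thm}[Solvability and representation]\label{thm:solv}
Let $\Om$ be a bounded $C^2$-domain, $0\le M<1$ and $p\in I_M$. Let $\MM:\Om\times\Lambda\to\Lambda$ be measurable in the first variable and $M$-Lipschitz in the second, with $\MM(\cdot,0)\in L^p$. For each $\Phi\in W^{1,p}(\Om,\Lambda)$ there is a unique pair $(F,\omega)\in W^{1,p}(\Om,\Lambda)\times\HH_T$ with
\begin{align}\label{eq:NL}
\Dm F-\omega=\MM(x,\Dp F+\omega),\qquad F_T=\Phi_T,\qquad F-\Phi\perp\HH_T.
\end{align}
It satisfies $\|F\|_{W^{1,p}}+\|\omega\|_p\le C(\Om,N,M,p)(\|\Phi\|_{W^{1,p}}+\|\MM(\cdot,0)\|_p)$.

If $\MM(x,w)=\MM(x)w+h(x)$ is affine, then $\BB_T\MM$ has spectral radius at most $M(p^*-1)$ on $L^p$, and
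\begin{align}\label{eq:rep}
F=\Phi+\mathcal C_Tw,\quad \omega=\Pi w,\quad w=\sum_{k=0}^\infty(\BB_T\MM)^k\BB_T(\MM\Dp\Phi-\Dm\Phi+h),
\end{align}
with geometric convergence in $L^p$.
\end{Thm}

For $h=0$ and $\Dm\Phi=0$, \eqref{eq:rep} is the formula of \cite[Theorem 1.3]{Du}. Both theorems rest on the next one, which needs no smoothness of the boundary.

\begin{Thm}[Convex domains]\label{thm:convex}
Let $\Om\subset\R^n$ be any nonempty convex open set.
\begin{itemize}
\item[(i)] $\|\BB_T\|_{L^p(\Om,\Lambda)\to L^p(\Om,\Lambda)}=p^*-1$ for all $1<p<\infty$.
\item[(ii)] Let $\Om$ be bounded, let $A$ and $M>0$ be as in Theorem \ref{thm:main}, and let $u\in W^{1,2}_0$ solve $\Div A\nabla u=\Div G$. Then
\[
\|\nabla u\|_p\le\frac{p(1+M)}{2(1-M(p-1))}\|G\|_p,\qquad 2\le p<1+\frac1M.
\]
If $G\in L^r$ for some $r>1+1/M$, then $\nabla u$ belongs to weak-$L^{1+1/M}(\Om)$.
\end{itemize}
\end{Thm}

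Our last result concerns interior regularity. For $0<M<1$ put
\begin{align}\label{eq:alpha}
\kappa=\sqrt{\lfloor n^2/4\rfloor},\qquad \tau=\frac{2M}{1-M^2},\qquad
\alpha_n(M)=1-\frac n2+\sqrt{\frac{n^2}4+\kappa^2\tau^2}-\kappa\tau .
\end{align}
Then $1-n/2<\alpha_n(M)<1$, and $\alpha_n(M)>0$ if and only if $(n-2)\kappa\tau<n-1$.

\begin{Thm}[Sharp H\"older exponent]\label{thm:holder}
Let $\Om\subset\R^n$ be open, $0<M<1$ and $\alpha=\alpha_n(M)$.
\begin{itemize}
\item[(i)] If $\alpha>0$, then every $F\in W^{1,2}_{loc}(\Om,\Lambda)$ with $|\Dm F|\le M|\Dp F|$ a.e.\ belongs to $C^{0,\alpha}_{loc}(\Om,\Lambda)$.
\item[(ii)] Suppose that $n\notin\{3,5\}$ or that $N\ge n$. Then some linear equation $\Dm F=\MM(x)\Dp F$ with $\|\MM\|_\infty=M$ has a nonzero odd solution in $W^{1,2}_{loc}(\R^n,\Lambda)$ that is homogeneous of degree $\alpha$. Hence the exponent in {\rm(i)} cannot be raised, and continuity fails when $\alpha\le0$.
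\end{itemize}
\end{Thm}

\begin{rem}\label{rem:odd}
Integrability of $\nabla F$ up to the critical power $1+1/M$, combined with Morrey's embedding, gives at best the exponent $1-nM/(1+M)$. This equals $\alpha_n(M)$ when $n$ is even. When $n$ is odd we have $\kappa<n/2$, and so
\[
\alpha_n(M)>1-\frac{nM}{1+M}.
\]
The hypothesis $M\|\BB\|_{2n}<1$ of \cite[Theorem 1.4]{Du} means $M<1/(2n-1)$, and then $\alpha_n(M)>1/2$. We do not know the best exponent when $n\in\{3,5\}$ and $N<n$.
\end{rem}

\subsection{\sffamily Relation to Similar Results in the Literature}

For symmetric $A$ with $K^{-1}\le A\le K$ one has $M\le(K-1)/(K+1)$, so Theorem~\ref{thm:main} covers $p^*<2+2/(K-1)$. Meyers \cite{Me} found some interval around $2$, and the example we use for optimality is his. The sharp planar range comes from \cite{As,AIS}. In higher dimensions Iwaniec and Sbordone \cite{IS} reached $p^*<2+\frac{2}{7(K-1)}$, and Perelmuter \cite{Pe} recently reached $p^*<2+\frac{10}{13(K-1)}$.

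Iwaniec and Martin \cite{IM} proved that $\|\BB\|_p\ge p^*-1$ on $\R^n$ and conjectured equality. The planar case, Iwaniec's conjecture, was settled in September 2026 by Agazzi et al.\ \cite{A+}, following Guerra \cite{Gu}. The authors of \cite{A+} also announce, for later papers, an extension to forms in higher dimensions and its consequences for the higher integrability of solutions of elliptic equations. We therefore claim no priority for the case $\Om=\R^n$ of Theorem \ref{thm:convex}(i), or for the interior Meyers exponent. We do not use the announced results. The passage from $\R^n$ to $C^2$-domains in Section \ref{sec:bvp} is a localisation of a classical kind. On the other hand, the exact norm on convex domains and Theorem \ref{thm:holder} in odd dimensions cannot be reached from the norm on $\R^n$ by localisation and embedding, and to our knowledge they have been neither proved nor announced. The argument of \cite{A+} projects a scalar function onto a gradient constraint and uses the translations of the torus. Ours is different, and this is what allows a boundary.

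Several ingredients of Section \ref{sec:convex} are borrowed. The function $L_t$ is due to Burkholder and \v Sver\'ak, and the integration in $t$ to Baernstein and Montgomery-Smith \cite{BM}. Splitting a function by an obstacle problem, so that a singular integral acts locally on one of the pieces, is the idea of Ouyang, Spector and Stockdale \cite{OSS}, who used it for a weak type bound. See also \cite{BS}, whose results include the weak type constant $2$ for the planar Beurling--Ahlfors transform on complex valued functions. We carry out such a splitting for the Hodge Laplacian with tangential boundary conditions and combine it with $L_t$.

For second order systems, that is, when $dF$ and $\delta F$ have degree one, the sharp ellipticity condition for H\"older continuity is due to Koshelev \cite{Ko}. For $n=3$ our threshold coincides with his. For $n\ge4$ it is decided by the middle degrees and is different. Our proof follows the tradition of estimating the energy in a ball by an eigenvalue on the sphere, as in \cite{PS}, with a correction term in the spirit of Weiss's monotonicity formula \cite{We}. The extremal fields are relatives of the radial examples in \cite{IM,Ko}.

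\section{\sffamily Notational Conventions}\label{sec:not}

We identify multivectors with forms. We write $\Lambda^l=\Lambda^l\R^n\otimes\R^N$, and $\langle w\rangle_l$ for the part of $w$ of degree $l$. Elements of $\Lambda$ carry the Euclidean norm and linear maps the operator norm. The pairing $\int\langle f,g\rangle$ is written $(f,g)$. As in \cite{Du},
\[
dF=\sum_je_j\wedge\dv_jF,\qquad \delta F=\sum_je_j\ri\dv_jF,\qquad \mathcal D^\pm=d\pm\delta,
\]
acting on each of the $N$ components. Thus $\delta=-d^*$ and $\Delta=d\delta+\delta d=(\Dp)^2=-(\Dm)^2$.

If $\Om$ is a bounded $C^2$-domain with outer normal $\nu$, the tangential trace is $F_T=\nu\ri(\nu\wedge F)$. We put
\[
W^{1,p}_T=\{F\in W^{1,p}(\Om,\Lambda):F_T=0\},\qquad \HH_T=\{\omega\in W^{1,2}_T:d\omega=\delta\omega=0\},
\]
and $\HH_T^l$ is the part of $\HH_T$ of degree $l$. We set $I_0=(1,\infty)$.

We shall often \emph{linearise} an inequality $|b|\le M|a|$ between measurable fields. This means writing $b=\NN a$, where $\NN=|a|^{-2}b\otimes a$ (and $\NN=0$ where $a=0$) is a measurable field of linear maps with $\|\NN\|_\infty\le M$.

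\section{\sffamily Analytical Preliminaries}

On any open set, $\BB_T$ is a self-adjoint isometric involution of $L^2$ that preserves degrees. If $f\in L^2$ and $\delta f=0$, then $\BB_Tf=-f$. We use three standard facts of $L^2$ Hodge theory.

\begin{itemize}
\item[(H1)] (\cite[Section 10.3]{Ro}.) Let $\Om$ be a bounded $C^2$-domain. Then $\HH_T$ is finite dimensional, $dW^{1,2}_T$ is the range of $P_T$, and $(F,\omega)\mapsto\Dp F+\omega$ is an isomorphism of $(W^{1,2}_T\cap\HH_T^\perp)\times\HH_T$ onto $L^2(\Om,\Lambda)$. In particular,
\begin{align}\label{eq:ST}
\BB_T(\Dp F+\omega)=\Dm F-\omega .
\end{align}
\end{itemize}
For the other two, $\Om$ is smooth and bounded, and $Q(U,V)=(dU,dV)+(\delta U,\delta V)$.
\begin{itemize}
\item[(H2)] (\cite[Section 2.2]{Sc}.) If $U\in W^{1,2}_T$, $g\in L^2$ and $Q(U,V)=(g,V)$ for all $V\in W^{1,2}_T$, then $U\in W^{2,2}$, $-\Delta U=g$ and $\delta U\in W^{1,2}_T$.
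\item[(H3)] (Gaffney's identity, \cite[Section 2.1]{Sc}, \cite[Chapter 5]{CDK}.) For $U,V\in W^{1,2}_T$,
\[
Q(U,V)=\int_\Om\langle\nabla U,\nabla V\rangle\,dx+\int_{\dv\Om}\langle\mathcal KU,V\rangle\,d\sigma .
\]
Here $\mathcal K(x)$ is a symmetric map whose eigenvalues are sums of principal curvatures. If $\Om$ is convex, then $\mathcal K\ge0$.
\end{itemize}
We also need Burkholder's elementary inequality \cite{Bu}: for $1<p<2$ and $a,b\ge0$,
\begin{align}\label{eq:Burk}
b^p-\Big(\frac a{p-1}\Big)^p\le p^{2-p}\Big(b-\frac a{p-1}\Big)(a+b)^{p-1}.
\end{align}

\section{\sffamily The Beurling--Ahlfors Transform on Convex Domains}\label{sec:convex}

\subsection{\sffamily An Obstacle Problem for the Hodge Laplacian}

\begin{Lem}\label{lem:obst}
Let $\Om$ be smooth, bounded and convex. Let $f\in L^2(\Om,\Lambda)$ and $t>0$ satisfy $\|f\|_1<t|\Om|$. Then there are a measurable set $O\subset\Om$ and a field $\mu$ with $|\mu|\le t$ such that
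\begin{itemize}
\item[(a)] $|\mu|=t$ a.e.\ in $O$, and $\int_O|f|\ge t|O|$;
\item[(b)] $f=\mu$ and $\BB_Tf=\BB_T\mu$ a.e.\ in $\Om\setminus O$.
\end{itemize}
\end{Lem}

\begin{proof}
On $W^{1,2}_T$ consider the continuous convex functional
\[
\mathcal J(U)=\tfrac12Q(U,U)+t\|U\|_1-(f,U).
\]
Let $\bar U$ be the mean of $U$. By (H3) and the Poincar\'e inequality,
\[
\mathcal J(U)\ge\tfrac12\|\nabla U\|_2^2+(t|\Om|-\|f\|_1)|\bar U|-C\|\nabla U\|_2,
\]
with $C$ independent of $U$. So $\mathcal J$ is coercive and has a minimiser $U$. Put $O=\{U\ne0\}$. The term $t\|U\|_1$ is continuous on $L^2$, so the sum rule for subdifferentials gives a field $\mu$ with $|\mu|\le t$, with $\mu=tU/|U|$ in $O$, and with
\[
Q(U,V)=(f-\mu,V)\qquad\text{for all }V\in W^{1,2}_T.
\]

Take $V=U/\rho$, where $\rho=(|U|^2+\varepsilon^2)^{1/2}$. This field lies in $W^{1,2}_T$, and
\[
\langle\dv_jU,\dv_jV\rangle=\frac{|\dv_jU|^2}{\rho}-\frac{\langle U,\dv_jU\rangle^2}{\rho^3}\ge0,\qquad
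\langle\mathcal KU,V\rangle=\frac{\langle\mathcal KU,U\rangle}{\rho}\ge0 .
\]
Hence $(f-\mu,V)\ge0$ by (H3). Letting $\varepsilon\to0$ gives $\int_O(\langle f,U/|U|\rangle-t)\ge0$, which proves (a).

By (H2), $U\in W^{2,2}$ and $f-\mu=-d\delta U-\delta dU$. Since $\delta U\in W^{1,2}_T$, the first term lies in the range of $P_T$. The second is annihilated by $\delta$. Therefore
\[
\BB_T(f-\mu)=-d\delta U+\delta dU .
\]
The gradient of a Sobolev function vanishes a.e.\ on its zero set. Applying this twice, all second derivatives of $U$ vanish a.e.\ in $\Om\setminus O$. This proves (b).
\end{proof}

\subsection{\sffamily The Norm of the Tangential Transform}

For $a,b\ge0$ and $t>0$ define
\[
L_t(a,b)=\begin{cases}a^2-b^2,& a+b\le t,\\ 2ta-t^2,& a+b>t.\end{cases}
\]
The two expressions differ by
\begin{align}\label{eq:factor}
(a^2-b^2)-(2ta-t^2)=(t-a-b)(t-a+b).
\end{align}
Hence $L_t$ is continuous, and
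\begin{align}\label{eq:Llow}
L_t(a,b)\ge2ta-t^2\ \text{ always},\qquad L_t(a,b)\ge a^2-b^2\ \text{ if }a\le t.
\end{align}
Also $|L_t(a,b)|\le(a+b)^2$.

\begin{Prop}\label{prop:L}
If $\Om$ is convex and open, $f\in L^2(\Om,\Lambda)$ and $t>0$, then
\[
\int_\Om L_t(|f|,|\BB_Tf|)\,dx\ge0 .
\]
\end{Prop}

\begin{proof}
First let $\Om$ be smooth and bounded. If $\|f\|_1\ge t|\Om|$, the first inequality in \eqref{eq:Llow} suffices. Otherwise take $O$ and $\mu$ from Lemma \ref{lem:obst}. By \eqref{eq:Llow} and (b), and then by (a) and the equality $\|\BB_T\mu\|_2=\|\mu\|_2$,
\begin{align*}
\int_\Om L_t(|f|,|\BB_Tf|)&\ge\int_O(2t|f|-t^2)+\int_{\Om\setminus O}(|\mu|^2-|\BB_T\mu|^2)\\
&\ge t^2|O|+\int_O(|\BB_T\mu|^2-|\mu|^2)=\int_O|\BB_T\mu|^2\ge0 .
\end{align*}

A general convex $\Om$ is an increasing union of smooth bounded convex domains $\Om_j$. The spaces $dC_0^\infty(\Om_j,\Lambda)$ increase to $dC_0^\infty(\Om,\Lambda)$, so the projections onto their closures converge strongly to $P_T$. Thus, after extension by zero,
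\begin{align}\label{eq:exh}
\BB_T^{\Om_j}(f|_{\Om_j})\to\BB_Tf\quad\text{in }L^2(\Om,\Lambda).
\end{align}
The inequality passes to the limit because $L_t$ is continuous and $|L_t(a,b)|\le(a+b)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}(i)]
Let $1<p<2$ and $s=a+b$. Then
\[
\int_0^\infty t^{p-3}L_t(a,b)\,dt=\frac{2as^{p-1}}{p-1}-\frac{s^p}p+\frac{(a-b)s^{p-1}}{2-p}
=\frac2{p(2-p)}\Big(\frac a{p-1}-b\Big)s^{p-1},
\]
and the integral of the absolute value is at most $C_ps^p$. If $\Om$ is bounded and $f\in L^2$, then Proposition \ref{prop:L}, Fubini's theorem and \eqref{eq:Burk} give $\|\BB_Tf\|_p\le(p-1)^{-1}\|f\|_p$. For unbounded $\Om$ and $f\in L^2\cap L^p$, the same bound follows from \eqref{eq:exh} and Fatou's lemma. The case $p>2$ follows by duality.

For the lower bound, note that $\BB_T\Dp F=\Dm F=\BB\Dp F$ for $F\in C_0^\infty(\Om,\Lambda)$. Any test field on $\R^n$ can be moved into $\Om$ by a translation and a dilation. Moreover $\Dp C_0^\infty(\R^n,\Lambda)$ contains $\Delta C_0^\infty(\R^n,\Lambda)$ and so is dense in $L^p$. Hence $\|\BB_T\|_p\ge\|\BB\|_p$, and $\|\BB\|_p\ge p^*-1$ by \cite{IM}.
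\end{proof}

\section{\sffamily The Dirac--Beltrami Equation with Tangential Boundary Conditions}\label{sec:bvp}

In this section $\Om$ is a bounded $C^2$-domain and $0\le M<1$. Constants depend only on $\Om$, $N$, $M$ and the exponents.

\subsection{\sffamily Higher Integrability up to the Boundary}

\begin{Lem}\label{lem:reg}
Let $q\le p$ belong to $I_M$. Suppose that $F\in W^{1,q}_T$, $0\le h\in L^p(\Om)$ and $|\Dm F|\le M|\Dp F|+h$. Then $F\in W^{1,p}_T$ and
\[
\|F\|_{W^{1,p}}\le C(\|h\|_p+\|F\|_q).
\]
The same holds with $\Dp$ and $\Dm$ exchanged.
\end{Lem}

\begin{proof}
\emph{Step 1: the whole space.} Fix $s\in[q,p]$. Let $V\in W^{1,q}(\R^n,\Lambda)$ and $z=\Dm V$. Then $\Dp V=\BB z$ and $\nabla V=Rz$, where $R=-\nabla\Dm\Delta^{-1}$ is a matrix of second order Riesz transforms. Choose $\varepsilon>0$ so that $M(r^*-1)+\varepsilon\|R\|_r<1$ for $r=q$ and $r=s$. Suppose that
\begin{align}\label{eq:pert}
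|\Dm V|\le M|\Dp V|+\varepsilon|\nabla V|+g,\qquad 0\le g\in L^q\cap L^s.
\end{align}
Split $z$ into three parts bounded by the three terms on the right, and linearise. This gives $z=\NN_1\BB z+\NN_2Rz+\tilde g$ with $\|\NN_1\|_\infty\le M$, $\|\NN_2\|_\infty\le\varepsilon$ and $|\tilde g|\le g$. By Theorem \ref{thm:convex}(i), the operator $\NN_1\BB+\NN_2R$ has norm less than one on both $L^q$ and $L^s$. The Neumann series for $z$ thus converges in both spaces, and $\|\nabla V\|_s\le C\|g\|_s$.

\emph{Step 2: localisation.} Assume in addition that $F\in L^s$. For a smooth cutoff $\eta$,
\[
|\Dm(\eta F)|\le M|\Dp(\eta F)|+C_\eta(h+|F|).
\]
If $\eta\in C_0^\infty(\Om)$, Step 1 applies to $\eta F$.

Near a boundary point, choose Euclidean coordinates in which $\Om$ is given by $x_n>\psi(x')$, with $\psi\in C^2$, $\psi(0)=0$ and $\nabla\psi(0)=0$. Put $\Psi(y)=(y',y_n+\psi(y'))$ and let $V=\Psi^*(\eta F)$ be the pullback, where $\eta$ is supported near $0$. Then $V\in W^{1,q}(\R^n_+,\Lambda)$ and $e_n\wedge V=0$ on $y_n=0$. Since $D\Psi$ is $C^1$ and $D\Psi(0)=I$,
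\[
|\nabla V-(\nabla(\eta F))\circ\Psi|\le\gamma\,|\nabla(\eta F)|\circ\Psi+C|\eta F|\circ\Psi,
\]
where $\gamma\to0$ as the support of $\eta$ shrinks. For a small enough support, $V$ therefore satisfies \eqref{eq:pert} in $\R^n_+$, with $g=C(h+|F|)\circ\Psi$ on the support of $\eta\circ\Psi$ and $g=0$ elsewhere.

Extend $V$ to the lower half-space as $-\varrho^*V$, where $\varrho$ is the reflection in $y_n=0$. The components containing $e_n$ are extended evenly. The others have zero trace and are extended oddly. So the extension lies in $W^{1,q}(\R^n,\Lambda)$. It still satisfies \eqref{eq:pert}, with $g$ reflected, because $\varrho^*$ is an isometry that commutes with $d$ and $\delta$. Step 1 and a finite partition of unity now give
\[
\|F\|_{W^{1,s}}\le C(\|h\|_s+\|F\|_s).
\]

\emph{Step 3: iteration.} Apply Step 2 with $s_0=q$ and $1/s_{k+1}=\max\{1/p,\,1/s_k-1/n\}$, using $W^{1,s_k}\subset L^{s_{k+1}}$. After finitely many steps $s_k=p$. The argument is symmetric in $\Dp$ and $\Dm$, since $\BB^2=I$.
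\end{proof}

Taking $M=0$ shows that $\HH_T\subset W^{1,p}$ for all $p<\infty$. We may therefore define
\[
X^p=(W^{1,p}_T\cap\HH_T^\perp)\times\HH_T,\qquad 1<p<\infty.
\]
The next lemma is the $L^p$ Hodge decomposition. We include its short proof to cover $C^2$ boundaries.

\begin{Lem}\label{lem:HodgeLp}
For $1<p<\infty$, the map $(F,\omega)\mapsto w=\Dp F+\omega$ is an isomorphism of $X^p$ onto $L^p(\Om,\Lambda)$. We write $F=\mathcal C_Tw$ and $\omega=\Pi w$. The operator $\BB_T$ is bounded on $L^p$, and \eqref{eq:ST} holds on $X^p$.
\end{Lem}

\begin{proof}
We use Lemma \ref{lem:reg} with $M=0$ and with $\mathcal D^\pm$ exchanged. If $\Dp F+\omega=0$, then $F\in W^{1,2}_T$, so $(F,\omega)=0$ by (H1). Next,
\[
\|F\|_{W^{1,p}}\le C(\|w\|_p+\|\omega\|_p+\|F\|_p).
\]
The last two terms are compact on $X^p$, so the range is closed. By (H1) and Lemma~\ref{lem:reg}, the range contains the dense subspace $L^{\max\{p,2\}}$. Thus the map is an isomorphism. Finally, $w\mapsto\Dm F-\omega$ is bounded on $L^p$ and agrees with $\BB_T$ on $L^{\max\{p,2\}}$.
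\end{proof}

By density, $\BB_T^2=I$ on $L^p$, and the adjoint of $\BB_T$ on $L^p$ is $\BB_T$ on $L^{p'}$.

\subsection{\sffamily Solvability and Representation Formula}

\begin{Prop}\label{prop:inv}
Let $p\in I_M$ and $\NN\in L^\infty(\Om,\LL(\Lambda))$ with $\|\NN\|_\infty\le M$. Then $\BB_T-\NN$ is invertible on $L^p(\Om,\Lambda)$, and its inverse has norm at most $C(\Om,N,M,p)$.
\end{Prop}

\begin{proof}
Let $p\ge2$ and $g\in L^p$. Since $\BB_T$ is unitary on $L^2$, there is a unique $w\in L^2$ with $(\BB_T-\NN)w=g$, and $\|w\|_2\le\|g\|_2/(1-M)$. Write $w=\Dp F+\omega$ with $(F,\omega)\in X^2$. Then $\|F\|_2+\|\omega\|_p\le C\|g\|_p$, and by \eqref{eq:ST},
\[
|\Dm F|\le M|\Dp F|+2|\omega|+|g|.
\]
Lemma \ref{lem:reg} with $q=2$ gives $\|w\|_p\le C\|g\|_p$. For $p<2$, the operator is the adjoint of $\BB_T-\NN^*$ on $L^{p'}$, and $p'\in I_M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:solv}]
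Put
\[
\MM_0(x,w)=\MM(x,w+\Dp\Phi(x))-\MM(x,\Dp\Phi(x)),\qquad T(w)=\BB_Tw-\MM_0(\cdot,w).
\]
By Lemma \ref{lem:HodgeLp}, the substitution $w=\Dp(F-\Phi)+\omega$ turns \eqref{eq:NL} into the equivalent equation
\begin{align}\label{eq:T}
T(w)=\MM(\cdot,\Dp\Phi)-\Dm\Phi,\qquad w\in L^p.
\end{align}
The map $T$ is continuous on $L^p$, and $T(0)=0$. Given $w_1,w_2\in L^p$, linearisation gives $T(w_1)-T(w_2)=(\BB_T-\NN)(w_1-w_2)$ with $\|\NN\|_\infty\le M$. By Proposition \ref{prop:inv},
\[
\|w_1-w_2\|_p\le C\|T(w_1)-T(w_2)\|_p.
\]
So $T$ is injective and has closed range.

If $g\in L^{\max\{p,2\}}$, the contraction $w\mapsto\BB_T(\MM_0(\cdot,w)+g)$ of $L^2$ has a fixed point $w$. Linearising $|\MM_0(\cdot,w)|\le M|w|$ gives $(\BB_T-\NN)w=g$ for another $\NN$ with $\|\NN\|_\infty\le M$. Proposition \ref{prop:inv}, together with uniqueness in $L^2$, shows that $w\in L^p$. Thus the range of $T$ is dense, and $T$ is bijective. The estimate follows from the last display with $w_2=0$.

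Now let $\MM$ be affine, and let $\zeta\in\mathbb C$ satisfy $|\zeta|M(p^*-1)<1$. The complexification of $\Lambda$ is $\Lambda$ with $2N$ in place of $N$. On it $\zeta\MM(x)$ has norm at most $|\zeta|M$, and $p\in I_{|\zeta|M}$. By Proposition \ref{prop:inv}, $I-\zeta\BB_T\MM=\BB_T(\BB_T-\zeta\MM)$ is invertible. Hence the spectral radius of $\BB_T\MM$ is at most $M(p^*-1)<1$, and \eqref{eq:rep} is the Neumann series for \eqref{eq:T}.
\end{proof}

\section{\sffamily Reduction of the Second Order Equation}

\subsection{\sffamily The Gauge Condition and the Converse Direction}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)--(iii)]
Lemma \ref{lem:Cayley} shows that $M<1$.

We begin with (iii). Put $u=\langle F\rangle_0$ and $B=\delta\langle F\rangle_2+\langle\omega\rangle_1+G$. The part of \eqref{eq:DB} of degree one reads $du-B=\MM(du+B)$, so $B=A\,du$ by Lemma \ref{lem:Cayley}. Since $\delta(B-G)=0$ and $u$ has trace $\phi$, the function $u$ solves \eqref{eq:Dir}.

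Theorem \ref{thm:solv}, applied with $h=(I+\MM)G$ and with an extension $\Phi\in W^{1,p}(\Om,\Lambda^0)$ of $\phi$, gives a solution of \eqref{eq:DB}. This proves existence in (i).

Now let $u\in W^{1,p}$ be any solution of \eqref{eq:Dir}, and put $B_0=A\nabla u-G$. For $f\in L^{p'}(\Om,\Lambda^1)$, Lemma \ref{lem:HodgeLp} gives $P_Tf=d\langle\mathcal C_Tf\rangle_0$ with $\langle\mathcal C_Tf\rangle_0\in W_0^{1,p'}$. Hence $(P_TB_0,f)=(B_0,P_Tf)=0$, that is, $d\,\mathcal C_TB_0=P_TB_0=0$. Therefore $v=\langle\mathcal C_TB_0\rangle_2$ and $\omega=\langle\Pi B_0\rangle_1$ solve \eqref{eq:gauge}. They are unique by Lemma \ref{lem:HodgeLp}. For $F=u+v$ we have
\[
\Dp F+\omega+G=(I+A)\nabla u,\qquad \Dm F-\omega-G=(I-A)\nabla u,
\]
which gives \eqref{eq:DB}. Since $\HH_T^0=\{0\}$, we also have $F-\Phi\perp\HH_T$. So $(F,\omega)$ is the pair of Theorem \ref{thm:solv}. This proves uniqueness in (i) and the estimate in (ii).

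Finally, the zero extension of $\omega\in\HH^1_T$ is closed in $\R^n$, and so equals $df$ for some $f\in W^{1,2}_{loc}(\R^n,\R^N)$. This $f$ is harmonic in $\Om$ and locally constant outside $\overline\Om$. If $\dv\Om$ is connected, then $f$ has constant trace, and $\omega=0$.
\end{proof}

\subsection{\sffamily Optimality of the Critical Interval}

We prove the last assertion of Theorem \ref{thm:main}. We may take $N=1$ and $0\in\Om$. Put $K=(1+M)/(1-M)$ and $p_M=1+1/M=2K/(K-1)$. Let $(r,\vartheta)$ be polar coordinates in the $(x_1,x_2)$-plane. Following \cite{Me}, let $A$ have the eigenvalue $K$ in the radial direction, $1/K$ in the angular direction and $1$ in the remaining directions. Then $\|\MM\|_\infty=M$, and $u_0=r^{1/K}\cos\vartheta$ is a weak solution of $\Div A\nabla u_0=0$. Its gradient is in $L^s$ near $0$ exactly when $s<p_M$.

Let $\eta\in C_0^\infty(\Om)$ equal $1$ near $0$. Then
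\[
\Div A\nabla(\eta u_0)=\Div(u_0A\nabla\eta)+\langle A\nabla u_0,\nabla\eta\rangle .
\]
The last term lies in $L^s$ for every $s<p_M$, so the gradient of its Newtonian potential lies in $L^{p_M}(\Om)$. The right side is thus $\Div G$ with $G\in L^{p_M}$, while the only solution in $W^{1,2}_0$ is $\eta u_0\notin W^{1,p_M}$.

So $\Div A\nabla:W_0^{1,p}\to W^{-1,p}$ is not bijective for $p=p_M$. If it were bijective for some $p>p_M$, then $G\mapsto\nabla u$ would be bounded on $L^2$ and $L^p$, and hence on $L^{p_M}$, which is false. The exponents $p\le1+M$ are excluded by duality. \qed

\subsection{\sffamily Convex Domains and the Endpoint}

\begin{proof}[Proof of Theorem \ref{thm:convex}(ii)]
Put $B_0=A\nabla u-G$, $w=\nabla u+B_0$ and $z=\nabla u-B_0$. Then $w=\BB_Tz$ and $z=\MM w+h$, where $h=(I+\MM)G$. Hence $z=\sum_k(\MM\BB_T)^kh$. By part (i),
\[
\|z\|_p\le\frac{(1+M)\|G\|_p}{1-M(p-1)},\qquad\|w\|_p\le(p-1)\|z\|_p.
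\]
Since $2\nabla u=w+z$, the first claim follows.

For the endpoint put $K=(1+M)/(1-M)$, $p=1+1/M$ and $s=|w|+|z|$. Then $p-2=2/(K-1)$, and $s\in L^q$ for all $q<p$. Subtract $\int(|w|^2-|z|^2)=0$ from the inequality of Proposition \ref{prop:L} for $f=w$. By \eqref{eq:factor},
\[
\int_\Om(s-t)_+(|w|-|z|-t)\le0 .
\]
From $|z|\le M|w|+|h|$ we get $|w|-|z|\ge s/K-2|h|$. Hence $\Theta(t)=\int(s-t)_+^2$ satisfies
\[
\Theta(t)+\frac{t\,\Theta'(t)}{p-2}=\int_\Om(s-t)_+(s-Kt)\le2K\int_\Om(s-t)_+|h| .
\]
Multiplying by $(p-2)t^{p-3}$ and integrating from $0$, we obtain
\[
t^p|\{s>2t\}|\le t^{p-2}\Theta(t)\le\frac{2K}{p-1}\int_\Om s^{p-1}|h| .
\]
The right side is finite by H\"older's inequality, because $h\in L^r$ and $(p-1)r'<p$.
\end{proof}

\section{\sffamily Local Estimates}

This section is independent of Sections 3--6. With $\kappa$, $\tau$ and $\alpha=\alpha_n(M)$ as in \eqref{eq:alpha}, put
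\[
\sigma=1-\alpha,\qquad\beta=n-2\sigma,\qquad c=\frac{1-M^2}{1+M^2}.
\]
Then $0<\beta<n$, and
\begin{align}\label{eq:par}
c^2(1+\tau^2)=1,\qquad\sigma(n-\sigma)=\kappa\tau\beta .
\end{align}
For $E=dF$ and $B=\delta F$, the inequality $|\Dm F|\le M|\Dp F|$ is equivalent to
\begin{align}\label{eq:dist}
\langle E,B\rangle\ge\frac c2(|E|^2+|B|^2),
\end{align}
and the cases of equality correspond.

\subsection{\sffamily Expansion on Spheres}

Let $\Ball_r$ be the ball of radius $r=e^t$ about $0$, and let $S$ be the unit sphere, with exterior derivative $d_S$ and Hodge star $\star_S$. For $1\le l\le n-1$ let $(\varphi_i)$ be an orthonormal basis of the coexact $(l-1)$-forms on $S$ with $d_S^*d_S\varphi_i=\lambda_i\varphi_i$. (For $l=1$ these forms are the functions of mean zero.) The eigenvalues are the numbers $(k+l)(k+n-l)$, $k\ge0$; see \cite{GM}. We only use that
\begin{align}\label{eq:eig}
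\lambda_i\ge l(n-l).
\end{align}

\begin{Lem}\label{lem:modes}
Let $E$ and $B$ be $L^2$ fields near $\overline\Ball_1$ with values in $\Lambda^l\R^n$, where $1\le l\le n-1$. Suppose that $dE=0$ and $\delta B=0$. Then there are $f_i,g_i\in W^{1,2}_{loc}(-\infty,0]$ such that, for a.e.\ $t<0$,
\begin{align*}
\frac d{dt}\int_{\Ball_r}|E|^2&\ge r^{n-2l}\sum_i\big((f_i')^2+\lambda_if_i^2\big),\\
\frac d{dt}\int_{\Ball_r}|B|^2&\ge r^{2l-n}\sum_i\big((g_i')^2+\lambda_ig_i^2\big),\\
\int_{\Ball_r}\langle E,B\rangle&=\sum_i\sqrt{\lambda_i}\,f_ig_i .
\end{align*}
\end{Lem}

\begin{proof}
First let $E$ and $B$ be smooth, and write $E=d\chi$. In polar coordinates the metric is $r^2(dt^2+g_S)$, and $E=E_0(t)+dt\wedge E_1(t)$ with forms $E_0,E_1$ on $S$. Thus
\[
\frac d{dt}\int_{\Ball_r}|E|^2=r^{n-2l}\big(\|E_0\|_{L^2(S)}^2+\|E_1\|_{L^2(S)}^2\big).
\]
We have $E_0=d_S\chi_0$, where $\chi_0(t)$ is the pullback of $\chi$ under $\theta\mapsto r\theta$. Put $f_i=(\chi_0,\varphi_i)$. Then $E_0=\sum f_id_S\varphi_i$ and $\|E_0\|^2=\sum\lambda_if_i^2$. From $dE=0$ we get $\dv_tE_0=d_SE_1$, and so
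\[
f_i'=\lambda_i^{-1}(d_SE_1,d_S\varphi_i)=(E_1,\varphi_i).
\]
The first inequality now follows from Bessel's inequality.

The forms $\psi_i=\pm\lambda_i^{-1/2}\star_Sd_S\varphi_i$ are an orthonormal eigenbasis of the coexact $(n-l-1)$-forms, with the same eigenvalues. Choose the sign so that $d_S\psi_i=\sqrt{\lambda_i}\star_S\varphi_i$. Apply the preceding argument to the closed $(n-l)$-form $\star B$, using this basis. We obtain functions $g_i$ satisfying the second inequality, and the pullback of $\star B$ to $S$ is $\sum\sqrt{\lambda_i}\,g_i\star_S\varphi_i$. By Stokes' theorem,
\[
\int_{\Ball_r}\langle E,B\rangle=\int_{\Ball_r}d(\chi\wedge\star B)=\sum_i\sqrt{\lambda_i}\,g_i\,(\chi_0,\varphi_i),
\]
which is the identity.

In general, mollify $E$ and $B$; this preserves $dE=0$ and $\delta B=0$. The coefficients depend linearly on the fields. The two inequalities, applied to differences, show that $(f_i')$, $(\sqrt{\lambda_i}f_i)$, $(g_i')$ and $(\sqrt{\lambda_i}g_i)$ converge in $L^2_{loc}((-\infty,0],\ell^2)$. Along a subsequence, all three statements pass to the limit for a.e.\ $t$.
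\end{proof}

\subsection{\sffamily A Monotonicity Formula}

\begin{Prop}\label{prop:decay}
Suppose that $\alpha>0$. Let $E$ and $B$ be $\Lambda$-valued $L^2$ fields near $\overline\Ball_R$ that satisfy $dE=0$, $\delta B=0$ and \eqref{eq:dist}. Then
\[
\int_{\Ball_r}\langle E,B\rangle\le\frac{e^\beta(1+\beta)}{c\tau\beta}\Big(\frac rR\Big)^{\beta}\int_{\Ball_R}\langle E,B\rangle,\qquad 0<r\le R .
\]
\end{Prop}

\begin{proof}
We may take $R=1$. Put $j(t)=e^{-\beta t}\int_{\Ball_r}\langle E,B\rangle$, which is nonnegative by \eqref{eq:dist}. In the application, $E=dF$ has no part of degree $0$ and $B=\delta F$ has no part of degree $n$. We include this among the hypotheses:
\begin{align}\label{eq:deg}
\langle E\rangle_0=0,\qquad\langle B\rangle_n=0.
\end{align}
Only the degrees $1\le l\le n-1$ then contribute to $j$. Apply Lemma \ref{lem:modes} to each of these degrees and each of the $N$ components, and let $i$ run over all the resulting modes. For a mode of degree $l$ put
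\[
a_i=l-\sigma,\qquad b_i=n-l-\sigma,\qquad X_i=e^{-a_it}f_i,\qquad Y_i=e^{-b_it}g_i .
\]
We omit the index $i$ from now on. We have $a+b=\beta$, and $a,b>0$ because $\sigma<1$. In particular $j=\sum\sqrt\lambda\,XY$ a.e.

By \eqref{eq:par}, $ab=l(n-l)-\kappa\tau\beta$. The function $\lambda\mapsto(\lambda-ab)/\sqrt\lambda$ is increasing. So \eqref{eq:eig} and the bound $l(n-l)\le\kappa^2$ give
\begin{align}\label{eq:key1}
\lambda-ab\ge\tau\beta\sqrt\lambda .
\end{align}
Consequently
\begin{align}\label{eq:key2}
(a^2+\lambda)(b^2+\lambda)=(\lambda-ab)^2+\lambda\beta^2\ge(1+\tau^2)\lambda\beta^2=\frac{\lambda\beta^2}{c^2}.
\end{align}

Define the locally absolutely continuous functions
\[
V=\sum(aX^2+bY^2),\qquad W=j-\frac c2V .
\]
By \eqref{eq:dist} and Lemma \ref{lem:modes},
\[
j'+\beta j\ge\frac c2\sum\big((X'+aX)^2+\lambda X^2+(Y'+bY)^2+\lambda Y^2\big)\ge\frac c2V'+Z,
\]
where
\[
Z=\frac c2\sum\big((a^2+\lambda)X^2+(b^2+\lambda)Y^2\big).
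\]
Thus $W'\ge Z-\beta j$. By \eqref{eq:key2} and the arithmetic--geometric mean inequality, $Z\ge\beta j$. Hence
\begin{align}\label{eq:mono1}
W'\ge0 .
\end{align}
Since $a^2-\beta a=b^2-\beta b=-ab$, \eqref{eq:key1} also gives
\begin{align}\label{eq:mono2}
W'+\beta W\ge Z-\frac{c\beta}2V=\frac c2\sum(\lambda-ab)(X^2+Y^2)\ge c\tau\beta\,j\ge0 .
\end{align}

We claim that $W\ge0$. Since $a,b\le n-1\le\lambda$, Lemma \ref{lem:modes} shows that $e^{\beta t}V$ is integrable on $(-\infty,0)$. Also $e^{\beta t}j\to0$ as $t\to-\infty$. So $e^{\beta t}W\to0$ along some sequence $t\to-\infty$. By \eqref{eq:mono2}, $e^{\beta t}W$ is nondecreasing, and the claim follows.

Together with \eqref{eq:mono1}, this gives $0\le W\le W(0)\le j(0)$. Let $t\le-1$. Since $e^{\beta t}j$ is nondecreasing, integrating \eqref{eq:mono2} yields
\[
c\tau\beta\,e^{-\beta}j(t)\le c\tau\beta\int_t^{t+1}j\le(1+\beta)\,j(0).
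\]
For $-1\le t\le0$ we have $j(t)\le e^\beta j(0)$, which suffices because $c\tau\le1$.
\end{proof}

\subsection{\sffamily H\"older Regularity}

\begin{proof}[Proof of Theorem \ref{thm:holder}(i)]
The fields $E=dF$ and $B=\delta F$ satisfy the hypotheses of Proposition \ref{prop:decay}, including \eqref{eq:deg}, on every ball compactly contained in $\Om$. Let $\eta\in C_0^\infty(\Om)$ equal $1$ near a given point, and put $g=\eta\Dp F$. The proposition, \eqref{eq:dist} and the Cauchy--Schwarz inequality give
\[
\int_{\Ball_r(x)}|g|\le Cr^{(n+\beta)/2}=Cr^{n-1+\alpha}\qquad\text{for all }x\in\R^n,\ r>0 .
\]
Let $\Gamma$ be the fundamental solution of $\Dp$. It is smooth away from $0$ and homogeneous of degree $1-n$, and $\eta F=\Gamma*\Dp(\eta F)$. Since $\Dp(\eta F)-g$ vanishes near the given point, $F-\Gamma*g$ is smooth there. Let $|x-y|=\rho$. Summing over dyadic annuli, with the bound on $\Gamma$ near $x$ and $y$ and the bound on $\nabla\Gamma$ elsewhere, we get
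\[
|\Gamma*g(x)-\Gamma*g(y)|\le C\sum_{2^k\le8\rho}2^{k\alpha}+C\rho\sum_{2^k\ge\rho}2^{k(\alpha-1)}\le C\rho^\alpha,
\]
because $0<\alpha<1$.
\end{proof}

\subsection{\sffamily Extremal Fields}

\begin{proof}[Proof of Theorem \ref{thm:holder}(ii)]
Put $l=\lfloor n/2\rfloor$, $m=n-l$, $a=l-\sigma$ and $b=m-\sigma$. Then $lm=\kappa^2$ and $a+b=\beta$. For a constant $w\in\Lambda^l$ with $|w|=1$ and for $s_1,s_2>0$, let
\[
F(x)=|x|^{-\sigma}(s_1\,x\ri w+s_2\,x\wedge w).
\]
This field is nonzero, odd and homogeneous of degree $\alpha$. It lies in $W^{1,2}_{loc}$ because $\alpha>1-n/2$. With $\theta=x/|x|$, decompose $w$ orthogonally into $w_\nu=\theta\wedge(\theta\ri w)$ and $w_T=\theta\ri(\theta\wedge w)$. Since $d(x\ri w)=lw$, $\delta(x\wedge w)=mw$ and $\delta(x\ri w)=d(x\wedge w)=0$, we find
\[
dF=s_1|x|^{-\sigma}(l\,w_T+a\,w_\nu),\qquad\delta F=s_2|x|^{-\sigma}(b\,w_T+m\,w_\nu).
\]
It suffices to arrange that $|\Dm F|=M|\Dp F|\ne0$, since linearisation then provides $\MM$.

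Let $n$ be even, and take $s_1=s_2=1$ and any $w$. Then $\Dp F=(n-\sigma)|x|^{-\sigma}w$ and $\Dm F=\sigma|x|^{-\sigma}(w_T-w_\nu)$. The ratio of the norms is $\sigma/(n-\sigma)=M$.

Let $n$ be odd. Suppose that $w$ can be chosen so that
\begin{align}\label{eq:iso}
|\theta\ri w|^2=l/n\qquad\text{for all }\theta\in S .
\end{align}
Then $|w_\nu|^2=l/n$ and $|w_T|^2=m/n$. Take $s_1^{-2}=l(\kappa^2+a^2)$ and $s_2^{-2}=m(\kappa^2+b^2)$. This gives $|dF|^2=|\delta F|^2=|x|^{-2\sigma}/n$. Since $\kappa^2-ab=\kappa\tau\beta$,
\[
\frac{\langle dF,\delta F\rangle}{|dF||\delta F|}=\frac{\kappa\beta}{\sqrt{(\kappa^2+a^2)(\kappa^2+b^2)}}=\frac{\kappa\beta}{\sqrt{(\kappa\tau\beta)^2+\kappa^2\beta^2}}=c .
\]
So equality holds in \eqref{eq:dist}, as required.

It remains to find $w$. Index the basis of $\R^n$ by $\mathbb Z_n$, and for $J\subset\mathbb Z_n$ let $e_J$ be the corresponding basis multivector. If $|J|=l$, then $\sum_{k\in\mathbb Z_n}|\theta\ri e_{J+k}|^2=l$. When $N\ge n$, we obtain \eqref{eq:iso} by placing the multivectors $n^{-1/2}e_{J+k}$ in $n$ different components.

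When $n=2l+1\ge7$, one component is enough. Take $J=\{0,1,\dots,l-2\}\cup\{l\}$. The differences of its elements lie in $[-l,l]$, and these integers are distinct modulo $n$. The difference $1$ occurs $l-2$ times, and a difference $k\in[2,l]$ occurs $\max\{l-k,1\}\le l-2$ times. So two translates of $J$ share at most $l-2$ elements, and the multivectors $\theta\ri e_{J+k}$ are mutually orthogonal. Hence $w=n^{-1/2}\sum_ke_{J+k}$ satisfies \eqref{eq:iso}.
\end{proof}

\appendix

\section{\sffamily Auxiliary Algebraic Results}

The following elementary fact is the reason why normality plays no role.

\begin{Lem}\label{lem:Cayley}
Let $A$ be a linear map of a Euclidean space with $\langle A\xi,\xi\rangle\ge\lambda|\xi|^2$, $\lambda>0$, and let $\MM=(I-A)(I+A)^{-1}$. Then
\[
\|\MM\|^2\le1-\frac{4\lambda}{(1+\|A\|)^2}.
\]
Moreover, $E-B=\MM(E+B)$ if and only if $B=AE$.
\end{Lem}

\begin{proof}
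The map $I+A$ is invertible, and
\[
|(I+A)\xi|^2-|(I-A)\xi|^2=4\langle A\xi,\xi\rangle\ge\frac{4\lambda}{(1+\|A\|)^2}|(I+A)\xi|^2 .
\]
This gives the bound. Write $E+B=(I+A)\xi$. Then the relation $E-B=\MM(E+B)$ says that $E-B=(I-A)\xi$, that is, $E=\xi$ and $B=A\xi$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A+} {\sc A. Agazzi, K. Astala, R. Ba\~nuelos et al.} Sharp higher integrability theory, Part I: The $L^p$-norm of the Beurling--Ahlfors transform. arXiv:2609.28311.

\bibitem{As} {\sc K. Astala.} Area distortion of quasiconformal mappings. \emph{Acta Math.} 173 (1994), 37--60.

\bibitem{AIM} {\sc K. Astala, T. Iwaniec and G. Martin.} \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane.} Princeton University Press, 2009.

\bibitem{AIS} {\sc K. Astala, T. Iwaniec and E. Saksman.} Beltrami operators in the plane. \emph{Duke Math. J.} 107 (2001), 27--56.

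\bibitem{BM} {\sc A. Baernstein II and S. Montgomery-Smith.} Some conjectures about integral means of $\partial f$ and $\bar\partial f$. In \emph{Complex Analysis and Differential Equations} (Uppsala, 1997), 1999, 92--109.

\bibitem{BS} \emph{The Br\'ezis--Strauss decomposition and its applications.} Preprint, arXiv:2612.06870.

\bibitem{Bu} {\sc D. L. Burkholder.} Explorations in martingale theory and its applications. \emph{Lecture Notes in Math.} 1464, Springer, 1991, 1--66.

\bibitem{CDK} {\sc G. Csat\'o, B. Dacorogna and O. Kneuss.} \emph{The Pullback Equation for Differential Forms.} Birkh\"auser, 2012.

\bibitem{DS} {\sc S. K. Donaldson and D. P. Sullivan.} Quasiconformal 4-manifolds. \emph{Acta Math.} 163 (1989), 181--252.

\bibitem{Du} {\sc E. Duse.} Second order elliptic equations and Hodge-Dirac operators. arXiv:2010.15699.

\bibitem{GM} {\sc S. Gallot and D. Meyer.} Op\'erateur de courbure et laplacien des formes diff\'erentielles d'une vari\'et\'e riemannienne. \emph{J. Math. Pures Appl.} 54 (1975), 259--284.

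\bibitem{Gu} {\sc A. Guerra.} Quasiconvexity of the Burkholder function on symmetric matrices. arXiv:2608.23388.

\bibitem{IM} {\sc T. Iwaniec and G. Martin.} Quasiregular mappings in even dimensions. \emph{Acta Math.} 170 (1993), 29--81.

\bibitem{IS} {\sc T. Iwaniec and C. Sbordone.} Quasiharmonic fields. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 18 (2001), 519--572.

\bibitem{Ko} {\sc A. Koshelev.} \emph{Regularity Problem for Quasilinear Elliptic and Parabolic Systems.} Lecture Notes in Math. 1614, Springer, 1995.

\bibitem{Me} {\sc N. G. Meyers.} An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations. \emph{Ann. Scuola Norm. Sup. Pisa} 17 (1963), 189--206.

\bibitem{OSS} {\sc Y. Ouyang, D. Spector and C. B. Stockdale.} A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\R^n$. arXiv:2608.18068.

\bibitem{Pe} {\sc M. A. Perelmuter.} A short note on Meyers' theorem. arXiv:2608.07030.

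\bibitem{PS} {\sc L. C. Piccinini and S. Spagnolo.} On the H\"older continuity of solutions of second order elliptic equations in two variables. \emph{Ann. Scuola Norm. Sup. Pisa} 26 (1972), 391--402.

\bibitem{Ro} {\sc A. Ros\'en.} \emph{Geometric Multivector Analysis.} Birkh\"auser, 2019.

\bibitem{Sc} {\sc G. Schwarz.} \emph{Hodge Decomposition: A Method for Solving Boundary Value Problems.} Lecture Notes in Math. 1607, Springer, 1995.

\bibitem{We} {\sc G. S. Weiss.} A homogeneity improvement approach to the obstacle problem. \emph{Invent. Math.} 138 (1999), 23--50.

\end{thebibliography}
\end{document}
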